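\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,urlcolor=black]{hyperref}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}

\newcommand{\m}{{\rm m}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbf T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\Gu}{\mathcal G^u}
\DeclareMathOperator{\osc}{osc}

\title[Positive central exponents and physical measures]{Positive central exponents and physical measures: the sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $C^r$ partially hyperbolic diffeomorphism, $r>1$, whose central bundle has dimension $d$ and maximal growth rate $R$. Lebesgue almost every point whose central Lyapunov exponents exceed $(1-1/d)R$ lies in the basin of a physical measure. We prove that the constant $1-1/d$ is optimal for every $d\geq2$. In particular, there is a $C^\infty$ partially hyperbolic diffeomorphism of $\mathbb T^6$ whose central exponents exist and are positive Lebesgue almost everywhere, and which has no physical measure and no SRB measure. This answers a question of Alves, Bonatti and Viana in the negative. The construction also gives a local diffeomorphism of $\mathbb T^3$ with only positive exponents almost everywhere and no absolutely continuous invariant probability.
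\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Viana \cite{V98} conjectured that a smooth map with only non-zero Lyapunov exponents at Lebesgue almost every point has an SRB measure. Partially hyperbolic diffeomorphisms with positive central exponents are a basic test case. Alves, Bonatti and Viana \cite{ABV} built physical measures for them under a stronger expansion hypothesis, and asked whether positivity of the exponents is enough. Andersson and V\'asquez \cite{AV} showed that it is, provided that positivity is observed inside \emph{every} strong unstable disk. Here we determine how large the exponents must be if one only looks at Lebesgue typical points. Positivity suffices when the central bundle is a line, and in no other dimension.

\subsection{Mostly expanding diffeomorphisms}

Let $M$ be a closed Riemannian manifold, and write $\m(A)=\|A^{-1}\|^{-1}$ for a linear isomorphism $A$. As in \cite{AV}, we call $f\in{\rm Diff}^r(M)$, $r>1$, \emph{partially hyperbolic} if it has a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles such that, for all $n\geq1$,
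\begin{gather*}
\|Df^n|E^s\|\leq C\mu_1^n,\qquad \m(Df^n|E^u)\geq C^{-1}\lambda_3^n,\\
C^{-1}\lambda_2^n\leq \m(Df^n|E^c)\leq\|Df^n|E^c\|\leq C\mu_2^n,
\end{gather*}
where $0<\mu_1<\lambda_2\leq\mu_2<\lambda_3$ and $\mu_1<1<\lambda_3$. We put $E^{cu}=E^c\oplus E^u$, $d=\dim E^c$ and
\[
\lambda^c(x)=\liminf_{n\to\infty}\frac1n\log\m(Df^n|E^c_x).
\]
The \emph{basin} of an invariant probability $\mu$ consists of the points whose empirical measures $\frac1n\sum_{j<n}\delta_{f^j(x)}$ converge to $\mu$, and $\mu$ is \emph{physical} if its basin has positive volume. We reserve the name \emph{SRB measure} for an invariant probability, hyperbolic or not, whose conditional measures on Pesin unstable manifolds are absolutely continuous. A \emph{Gibbs $u$-state} is defined in the same way with strong unstable manifolds, and $\Gu(f)$ is the set of these.

\begin{defi}[\cite{AV}]
The diffeomorphism $f$ is {\bf mostly expanding} if $\lambda^c>0$ almost everywhere for each $\mu\in\Gu(f)$.
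\end{defi}

This holds when $\lambda^c>0$ on a set of positive leaf volume in each strong unstable disk. By Theorems B and C of \cite{AV}, the condition is open, and it gives finitely many physical measures whose basins have full volume.

\subsection{A threshold for the existence of physical measures}

For an invariant probability $\mu$ and a point $x$, let
\begin{gather*}
\Lambda^c(f,\mu)=\int\lambda^c\,d\mu,\qquad J^c(f,\mu)=\frac1d\int\log|\det Df|E^c|\,d\mu,\\
J^c(x)=\limsup_{n\to\infty}\frac1{dn}\log|\det Df^n|E^c_x|.
\end{gather*}
With the convention $\sup\emptyset=-\infty$, define
\[
\beta(f)=\sup\{J^c(f,\mu)\::\:\mu\in\Gu(f),\ \Lambda^c(f,\mu)\leq0\}.
\]
By \cite[Lemma 3.2]{AV}, $f$ is mostly expanding exactly when $\beta(f)=-\infty$. The two theorems just quoted are therefore the case $\beta(f)=-\infty$ of the following statement.

\begin{maintheorem}\label{mteo:A}
Let $f\in{\rm Diff}^r(M)$, $r>1$, be partially hyperbolic. For each real $b>\beta(f)$ there are finitely many ergodic physical SRB measures whose basins cover Lebesgue almost every point of $\{J^c\geq b\}$. The function $\beta$ is upper semicontinuous on the set of such diffeomorphisms, for the $C^1$ topology.
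\end{maintheorem}

One can bound $\beta(f)$ without knowing the Gibbs $u$-states. Let
\[
R(f)=\lim_{n\to\infty}\frac1n\log\max_{x\in M}\|Df^n|E^c_x\|.
\]

\begin{maincorollary}\label{mteo:B}
For $f$ as above, Lebesgue almost every $x$ with
\begin{equation}\label{eq:threshold}
\limsup_{n\to\infty}\frac1n\log\m(Df^n|E^c_x)>\Big(1-\frac1d\Big)R(f)
\end{equation}
lies in the basin of an ergodic physical SRB measure.
\end{maincorollary}

These two statements are short consequences of the compactness argument of \cite{AV} and a theorem of Alves, Dias, Luzzatto and Pinheiro \cite{ADLP}, which already contains the case $d=1$ of the corollary.

\subsection{Positive exponents without physical measures}

The question of Alves, Bonatti and Viana (see \cite[\S1.2]{AV}) is whether $\lambda^c>0$ on a set of positive, or full, volume forces the existence of a physical measure. A positive answer would suggest that the right-hand side of \eqref{eq:threshold} can be replaced by zero. Our main result is that the constant $1-1/d$ cannot be lowered at all.

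\begin{maintheorem}\label{mteo:C}
Let $d\geq2$ and $0\leq c<1-1/d$. There are a $C^\infty$ partially hyperbolic diffeomorphism $f$ of $\mathbb T^{2d+2}$ with $\dim E^c=d$, and a number $\chi>cR(f)\geq0$, with the following properties.
\begin{enumerate}
\item For Lebesgue almost every $x$,
\[
\lim_{n\to\infty}\frac1n\log\m(Df^n|E^c_x)=\lim_{n\to\infty}\frac1n\log\|Df^n|E^c_x\|=\chi,
\]
and $\frac1n\log\|Df^n_xv\|$ has a non-zero limit for every $v\in T_xM\setminus\{0\}$.
\item The empirical measures of Lebesgue almost every point diverge. In particular, $f$ has no physical measure.
\item $f$ has no SRB measure.
\end{enumerate}
\end{maintheorem}

Thus ``every strong unstable disk'' cannot be relaxed to ``almost every'' in the criterion of \cite{AV}. Moreover, if exponents mean the pointwise limits in (1), then Viana's conjecture fails, whether it asks for a physical measure or for an SRB measure. The same happens for local diffeomorphisms; see \cite{P} for the conjecture in that setting.

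\begin{maintheorem}\label{mteo:D}
Every torus of dimension at least three carries a $C^\infty$ local diffeomorphism $f$ for which $\frac1n\log\m(Df^n_x)$ converges Lebesgue almost everywhere to a positive constant, and which has no absolutely continuous invariant probability and no physical measure.
\end{maintheorem}

The known positive results all assume more. Burguet and Yang \cite{BY} ask that some limit $\mu$ of the empirical measures satisfy $\Lambda^c(f,\mu)>0$. Mohammadpour \cite{Mo} asks for an additional dominated splitting. Cao and Mi \cite{CM} impose sign conditions on all ergodic Gibbs $u$-states. Viana's conjecture holds for $C^\infty$ surface diffeomorphisms with a positive exponent \cite{B24,BCS}. Ben Ovadia and Burguet \cite{BOB} prove a version of it in all dimensions, with modified exponents that involve averages along the orbit. Theorem~\ref{mteo:C} shows that some such modification is necessary.

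Partially hyperbolic systems without physical measures were known; see \cite{CYZ} and the products with Bowen's eye discussed in \cite{BOB,CM}. A product whose central leaves are the compact fibers cannot expand all central directions on a set of positive volume, since the fibers have finite volume. Burguet \cite{B20} has examples in finite smoothness in which typical points have a positive exponent that their empirical measures do not account for.

Our construction borrows several ideas. It deforms a linear Anosov map in the manner of Smale \cite{S}, Ma\~n\'e \cite{M} and Bonatti and Viana \cite{BV}. Prescribing longer and longer itineraries by flat corrections at a tangency comes from the wandering domains of Colli and Vargas \cite{CV} and Kiriki and Soma \cite{KS}. Admissible curves for a sinusoidal coupling are due to Viana \cite{V97}, and their use as a random walk follows Dolgopyat \cite{D}. We combine these so that the central coordinates take turns: one keeps time while the others are expanded.

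Section~\ref{sec:prelim} states the results that we quote, and Section~\ref{sec:A} proves Theorem~\ref{mteo:A} and Corollary~\ref{mteo:B}. The example is built in Section~\ref{sec:DA} and analyzed in Section~\ref{sec:CD}.

\section{Preliminaries}\label{sec:prelim}

All diffeomorphisms in this section and the next are partially hyperbolic and of class $C^r$, $r>1$.

\begin{prop}[{\cite[\S11.2]{BDV}}]\label{prop:gibbs}
The set $\Gu(f)$ is weak* compact. For Lebesgue almost every $x$, it contains all accumulation points of the empirical measures of $x$.
\end{prop}

\begin{prop}[\cite{Y}]\label{prop:yang}
If $f_n\to f$ in the $C^1$ topology, $\mu_n\in\Gu(f_n)$ and $\mu_n\to\mu$, then $\mu\in\Gu(f)$.
\end{prop}

\begin{prop}[{\cite[Theorem A]{ADLP}}]\label{prop:ADLP}
Given $g$ and $c>0$, there are finitely many ergodic physical SRB measures of $g$ whose basins cover Lebesgue almost every point of
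\[
H(g,c)=\Big\{x\::\:\limsup_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\log\m(Dg|E^{cu}_{g^j(x)})\geq c\Big\}.
\]
\end{prop}

Put $L_n(f,\mu)=\int\log\m(Df^n|E^{cu})\,d\mu$. For invariant $\mu$ this sequence is superadditive. By domination, $\m(Df^n|E^{cu})$ and $\m(Df^n|E^c)$ agree up to a bounded factor. Kingman's theorem then gives
\begin{equation}\label{eq:sup}
\Lambda^c(f,\mu)=\sup_{n\geq1}\frac1nL_n(f,\mu).
\end{equation}
In particular $\Lambda^c$ is lower semicontinuous in $(f,\mu)$, for the $C^1$ and weak* topologies, while $J^c$ is continuous.

\section{Proof of Theorem~\ref{mteo:A} and Corollary~\ref{mteo:B}}\label{sec:A}

\begin{proof}[Proof of Theorem~\ref{mteo:A}]
We follow \cite[\S4]{AV}, with $\Gu(f)$ replaced by the compact set
\[
\mathcal K=\{\mu\in\Gu(f)\::\:J^c(f,\mu)\geq b\}.
\]
As $b>\beta(f)$, we have $\Lambda^c>0$ on $\mathcal K$. By \eqref{eq:sup}, finitely many of the open sets $\{L_n>0\}$ cover $\mathcal K$. Let $q$ be a common multiple of the corresponding integers $n$. Superadditivity and compactness give $c>0$ with $L_q\geq c$ on $\mathcal K$.

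Let $x$ be as in Proposition~\ref{prop:gibbs}, with $J^c(x)\geq b$. Some accumulation point of its empirical measures lies in $\mathcal K$. So the Birkhoff averages of $\log\m(Df^q|E^{cu})$ along the $f$-orbit of $x$ have upper limit at least $c$. Splitting the sums into residue classes modulo $q$, we find $0\leq i<q$ with $f^i(x)\in H(f^q,c)$. Now apply Proposition~\ref{prop:ADLP} to $f^q$. For each of the finitely many measures $\nu$ that it provides, $\frac1q\sum_{j<q}f^j_*\nu$ is an ergodic SRB measure of $f$, and its basin contains the $f^q$-basin of $\nu$ and all its preimages. This proves the first assertion.

Suppose that $f_n\to f$ and that $\beta(f_n)>b$ for some real $b$. Take $\mu_n\in\Gu(f_n)$ with $\Lambda^c(f_n,\mu_n)\leq0$ and $J^c(f_n,\mu_n)>b$. By Proposition~\ref{prop:yang} and \eqref{eq:sup}, any accumulation point $\mu$ lies in $\Gu(f)$ and satisfies $\Lambda^c(f,\mu)\leq0$ and $J^c(f,\mu)\geq b$. Hence $\beta(f)\geq b$.
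\end{proof}

The finite values of $\beta$ are locally bounded below, so upper semicontinuity does contain the openness of $\{\beta=-\infty\}$.

\begin{proof}[Proof of Corollary~\ref{mteo:B}]
The number $dJ^c(f,\mu)$ is the integral of the sum of the $d$ central exponents, so it is at most $\Lambda^c(f,\mu)+(d-1)R(f)$. Thus $\beta(f)\leq(1-1/d)R(f)$. The left-hand side of \eqref{eq:threshold} is at most $J^c(x)$. Apply Theorem~\ref{mteo:A} to all rational $b>\beta(f)$.
\end{proof}

\section{A derived from Anosov construction}\label{sec:DA}

We first describe the intended motion. The central coordinates are $x_1,\dots,x_{d-1}$ and $y$, and a typical orbit goes through consecutive stages. In stage $k$ the coordinate $y$ acts as a clock, following a prescribed itinerary of length comparable to $k^2$. Meanwhile the $x_j$ are strongly expanded, wrap around the torus, and are then gathered by a sink. The contraction needed to gather them is much weaker than the expansion that they have received. The central coordinates are then permuted cyclically, and $x_{d-1}$ becomes the clock of stage $k+1$. A fast Anosov factor supplies noise, which gives every orbit that drops out another chance to start.

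Fix integers $d\geq2$ and $p\geq1$, and put
\[
\kappa=100,\qquad\sigma=\kappa^{-(p+2)}.
\]
There are four more parameters, chosen in this order:
\begin{equation}\label{eq:order}
\lambda\text{ large},\qquad k_0\text{ large},\qquad\delta\text{ small},\qquad\Delta\text{ large}.
\end{equation}
Each is subject to finitely many conditions, which involve only the earlier ones. The letter $C$ denotes constants that depend on none of the four.

\subsection{Boxes}

Let $\T=\R^2/(10^4\Z)^2$. Let $e,e'$ be unit unstable and stable eigenvectors of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $L$ and $B$ be powers of this matrix with unstable eigenvalues $\lambda$ and $\Delta$. We use the chart $(y,t)\mapsto ye+te'$ on $[-10^3,10^3]^2$. A \emph{segment} is a non-degenerate straight segment of $\T$ parallel to $e$. The linear flow along $e$ is minimal, so there is $\ell_*$ such that every segment of length $\ell_*$ meets every translate of $\{0\}\times[-\frac12,\frac12]$. For a Borel set $Z\subset\T$, let $\|Z\|$ be the supremum of the length of $Z\cap J$ over all segments $J$ of length one.

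The manifold is $M=\T\times N$, where $N=\T^{d}$. Its points are written
\[
w=(\theta,z),\qquad z=(X_1,\dots,X_{d-1},Y),
\]
with $X_j=(x_j,s_j)$ and $Y=(y,t)$ when these lie in the chart. We identify a subset of $N$ with its product with $\T$. Let $E^c\cong\R^d$ be the constant bundle spanned by the copies $\partial_{x_1},\dots,\partial_{x_{d-1}},\partial_y$ of $e$. Let $\vartheta=\vartheta(\theta)\in\R/\Z$ be the first standard coordinate of $\theta$ divided by $10^4$. Let $e_0$ be the multiple of $e$ in the $\theta$-factor with $\vartheta(\tau e_0)=\tau$, and put $E^{cu}=E^c\oplus\R e_0$.

We use five boxes, with centers $y_i$ and targets $\bar y_i$:
\[
\begin{array}{c|ccccc}
i&1&2&3&4&5\\ \hline
y_i&0&10&290&300&310\\
\bar y_i&0&300&300&300&0\\
\text{role}&\text{expand}&\text{add noise}&\text{gather}&\text{gather}&\text{permute}
\end{array}
\]
Write $\eta=y-y_5$, and let $\varrho$ be the Euclidean norm of $(x_1,\dots,x_{d-1},\eta)$. For $0<r\leq3$ define the disjoint subsets of $N$
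\begin{align*}
Q_i(r)&=\{|y-y_i|\leq r,\ |t|\leq r\},\qquad 1\leq i\leq4,\\
Q_5(r)&=\{\varrho\leq r,\ |t|\leq r,\ |s_j|\leq r\text{ for all }j\},
\end{align*}
and call their union $Q(r)$. The $X_j$ are unrestricted in $Q_1,\dots,Q_4$.

Fix a smooth even function $\zeta$ that equals $1$ on $[-2,2]$, vanishes outside $(-3,3)$, and has $\zeta'<0$ on $(2,3)$. Put
\[
\omega_i(Y)=\zeta(y-y_i)\zeta(t),\qquad \alpha(z)=\zeta(\varrho)\zeta(t)\prod_j\zeta(s_j),
\]
extended by zero outside the charts.

\subsection{The sink}

Define $G:\T\to\T$ by
\[
G(X)=LX+(\sigma-\lambda)\,\omega_1(X)\,x\,e,\qquad X=(x,s),
\]
and let $G'$ be its derivative along $e$. On $[-3,3]^2$ a lift of $G$ is
\[
(x,s)\mapsto(x\,\Theta(x,s),s/\lambda),\qquad\Theta=\sigma\omega_1+\lambda(1-\omega_1).
\]
There $G'=\Theta+x\,\partial_x\Theta$ and $x\,\partial_x\Theta\geq0$. Hence $\sigma\leq G'\leq C\lambda$ everywhere. On the closure of $U=(-2,2)^2$ we have $G(x,s)=(\sigma x,s/\lambda)$, so $G(\overline U)\subset U$. The compact sets
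\[
Z_n=\{X\::\:G^n(X)\notin U\}
\]
therefore satisfy $Z_{n+1}\subset\operatorname{int}Z_n$.

\begin{lema}\label{le:sink}
$\|Z_n\|$ tends to zero exponentially fast.
\end{lema}

\begin{proof}
Suppose that $G'(X)\leq1$. Then $X=(x,s)\in(-3,3)^2$ and $\Theta(x,s)\leq1$. Also $\Theta(x,0)<1$. This is clear if $|x|\leq2$; otherwise $x\,\partial_x\Theta>0$ and $\Theta(x,0)\leq\Theta(x,s)<1$. So the first iterate does not increase $|x|$ and brings $s$ into $[-2,2]$, and each later iterate multiplies the first coordinate by at most $\Theta(x,0)$. The orbit tends to $0$.

It follows that $G'>1$ on $Z_\infty=\bigcap Z_n$. Hence $G'\geq\lambda_0>1$ on some $Z_{n_0}$. The set $Z_\infty$ contains no segment, since the images of one would be arbitrarily long and would miss $U$.

Take $0<\rho<1$ such that the closed $\rho$-neighborhood of $Z_{n_0+1}$ lies in $Z_{n_0}$. By compactness there are $n_1>n_0$ and $\rho'>0$ such that each segment of length $2\rho$ has a subsegment of length $\rho'$ disjoint from $Z_{n_1}$.

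Let $J$ be a unit segment and $X\in J\cap Z_{n+n_1}$. Let $I_X\ni X$ be the segment that $G^n$ maps onto the segment of radius $\rho$ about $G^n(X)$. By backward induction on $i\leq n$, the segment $G^i(I_X)$ is within $\rho\lambda_0^{i-n}$ of $G^i(X)$, and so lies in $Z_{n_0}$. Consequently $I_X\subset Z_{n+n_0}$, and the distortion of $G^n$ on $I_X$ is bounded independently of $n$ and $X$. So a fixed proportion $c>0$ of $I_X$ lies outside $Z_{n+n_1}$.

Cover $J\cap Z_{n+n_1}$ by finitely many $I_X$, with no point in more than two of them. Writing $z_n$ for the length of $J\cap Z_n$, we get
\[
c\,z_{n+n_1}\leq2\,(z_{n+n_0}-z_{n+n_1}+2\lambda_0^{-n}).
\]
Thus $z_{n+n_1}\leq\frac2{2+c}(z_{n+n_0}+2\lambda_0^{-n})$, uniformly in $J$.
\end{proof}

\subsection{The itineraries}

For $i\leq4$ let $h_i(y)=\bar y_i+\kappa(y-y_i)$. For $k\geq1$ put $m_k=(k+k_0)^2$. Let $\iota_k=3$ if $\lfloor\log_2k\rfloor$ is even, and $\iota_k=4$ otherwise. The $k$th itinerary is the word
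\[
\underbrace{1\cdots1}_{pm_k}\ 2\ \underbrace{\iota_k\cdots\iota_k}_{m_k},\qquad\text{of length }\ell_k=(p+1)m_k+1.
\]
Let $h^{(k)}$ be the affine map obtained by applying the $h_i$ in this order; its slope is $\kappa^{\ell_k}$. Append the letter $5$ to the word. Then $|y_{i'}-\bar y_i|\leq10$ whenever $i'$ follows $i$, and backward induction gives:
\begin{itemize}
\item[(I)] If $|h^{(k)}(y)-y_5|\leq1$, then in the computation of $h^{(k)}(y)$ each map $h_i$ is applied to a point within $0.11$ of $y_i$.
\end{itemize}
Define $c_k$ by
\[
h^{(k)}(c_k)=y_5+20\kappa^{-k}.
\]
By (I), $|c_k|\leq11\kappa^{-m_k}$. We also put $c_\infty=0$, with itinerary $111\cdots$ and $\ell_\infty=\infty$.

Let $\phi:\R\to\R$ be the even function with $\phi(0)=0$, $\phi=c_2$ on $[1,\infty)$, and
\[
\phi=c_{k+1}\quad\text{on }[2\kappa^{-k},\kappa^{1-k}],\qquad k\geq1,
\]
interpolated on each $[\kappa^{-k},2\kappa^{-k}]$ by a rescaled copy of one fixed smooth step. Its $r$th derivative on that interval is $O_r(\kappa^{rk-m_k})$. So $\phi$ is $C^\infty$, and $\|\phi\|_{C^1}\to0$ as $k_0\to\infty$. We require $|\phi|,|\phi'|\leq\frac1{10}$ and $|\phi|\max|\partial_y\alpha|\leq\frac12$. Two properties of $\phi$ will be used:
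\begin{itemize}
\item[(II)] If $3\leq\kappa^k|\eta|\leq30$ and $1\leq b\leq2$, then $\phi=c_{k+1}$ near $b\eta$.
\item[(III)] For every $\eta\in\R$, at least one of $\phi(\eta)$, $\phi(2\eta)$ equals some $c_k$, $k\leq\infty$.
\end{itemize}

\subsection{The diffeomorphism}

The map on $N$ is a composition of four maps.

\smallskip\noindent\emph{The permutation.} Take a smooth path $(O_r)_{0\leq r\leq1}$ in $SO(d)$ from the identity to
\[
O_1(x_1,\dots,x_{d-1},\eta)=((-1)^{d-1}\eta,x_1,\dots,x_{d-1}).
\]
Let $\cR:N\to N$ apply $O_{\alpha(z)}$ to $(x_1,\dots,x_{d-1},\eta)$ and fix the other coordinates. It preserves $\alpha$, so it is a diffeomorphism. It also preserves each $Q_i(r)$.

\smallskip\noindent\emph{The sweep.} Take a smooth $\psi\geq0$ on $N$ with zero set $Q(1)$, and let $\Psi_u$ be the flow of $\psi\,\partial_y$. On a line in the direction $\partial_y$, every component of the complement of $Q(1)$ has length at least $8$, and is an orbit of the flow. By compactness there is $u_0>0$ such that
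\begin{equation}\label{eq:sweep}
\{\Psi_u(z)\::\:|u|\leq u_0\}\text{ has length at least }7.5\text{ for all }z\notin Q(5/4).
\end{equation}
Fix disjoint open arcs $J_0,J_1,J_2\subset\R/\Z$, and smooth functions $a,b,u$ on $\R/\Z$ with values in $[1,\kappa]$, $[1,2]$ and $[-u_0,u_0]$, such that:
\begin{itemize}
\item on $J_0$ we have $a=b=1$, and $u$ takes both values $\pm u_0$;
\item on $J_n$, $n=1,2$, we have $u=0$ and $b=n$, and $a(J_n')=[1,\kappa]$ for some compact arc $J'_n\subset J_n$.
\end{itemize}

\smallskip\noindent\emph{The correction.} Let $\Sigma_\vartheta$ add $\alpha(z)\phi(b(\vartheta)x_1)/a(\vartheta)$ to $y$ and fix the other coordinates. By the bounds on $\phi$, it is a diffeomorphism that moves points by at most $\frac1{10}$.

\smallskip\noindent\emph{The hyperbolic step.} Choose $r_i\in[0,\ell_*]$ and $|t_i|\leq\frac12$ with
\[
L(y_i,0)+r_ie=(\bar y_i,t_i),\qquad 1\leq i\leq5.
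\]
Put $a_i=\kappa$ for $i\leq4$, $a_5=a(\vartheta)$, and $g=1-\omega_3-\omega_4$. Define $\Gamma_\vartheta:N\to N$ by
\begin{align*}
X_j&\mapsto LX_j+\big[(1-g(Y)^2)(\sigma-\lambda)\omega_1(X_j)x_j+\omega_2(Y)\sin2\pi\vartheta\big]e,\\
Y&\mapsto H_\vartheta(Y)=LY+\sum_{i=1}^5\omega_i(Y)\big[r_i+(a_i-\lambda)(y-y_i)\big]e.
\end{align*}
Note that $H_\vartheta$ differs from $L$ by a displacement along $e$ of size at most $3\lambda+\ell_*$.

\smallskip
Finally, set
\[
f(\theta,z)=\big(B\theta,\ \Gamma_\vartheta\circ\Psi_{u(\vartheta)}\circ\Sigma_\vartheta\circ\cR(z)\big),\qquad\vartheta=\vartheta(\theta).
\]

The following formulas are read off from the definitions. They hold near $Q_i(3/4)$ for every $\vartheta$, and on $Q_i(3/2)$ when $u(\vartheta)=0$. For $i\leq4$,
\begin{equation}\label{eq:local}
y\mapsto h_i(y),\qquad
X_j\mapsto\begin{cases}LX_j,&i=1,\\ LX_j+(\sin2\pi\vartheta)\,e,&i=2,\\ G(X_j),&i=3,4.\end{cases}
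\end{equation}
For $i=5$, with the convention $x_0=(-1)^{d-1}\eta$,
\begin{equation}\label{eq:swap}
y\mapsto a(\vartheta)x_{d-1}+\phi(b(\vartheta)\eta),\qquad X_j\mapsto L(x_{j-1},s_j).
\end{equation}
In all five cases $t\mapsto t_i+t/\lambda$, so the image has $|t|\leq3/4$.

\begin{prop}\label{prop:PH}
The map $f$ is a $C^\infty$ partially hyperbolic diffeomorphism with central bundle $E^c$, and
\begin{equation}\label{eq:bounds}
C^{-1}\lambda^{-1/2}\leq\m(Df|E^c)\leq\|Df|E^c\|\leq C\lambda.
\end{equation}
\end{prop}

\begin{proof}
On the support of $\omega_i$, the derivative of $H_\vartheta$ along $e$ is
\[
\omega_ia_i+(1-\omega_i)\lambda+\partial_y\omega_i\cdot\big[r_i+(a_i-\lambda)(y-y_i)\big].
\]
The last term is non-negative once $2(\lambda-\kappa)\geq\ell_*$. So the derivative lies in $[1,C\lambda]$ everywhere. The derivative of the new $X_j$ with respect to $x_j$ is
\[
g^2\lambda+(1-g^2)G'(X_j)\in[\sigma+g^2(\lambda-\sigma),\,C\lambda].
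\]
Each of these maps of $\T$ sends every line parallel to $e$ diffeomorphically onto its image under $L$, and acts transversally as $L$ does. Hence $\Gamma_\vartheta$ and $f$ are diffeomorphisms.

The only other non-zero entries of the triangular matrix $D\Gamma_\vartheta|E^c$ are the derivatives of the new $X_j$ with respect to $y$. They are bounded by $C(1+g\lambda)$. Since
\[
\frac{1+g\lambda}{\sigma+g^2(\lambda-\sigma)}\leq C\sqrt\lambda,
\]
the inverse matrix has norm at most $C\sqrt\lambda$. The central derivatives of $\cR$, $\Sigma_\vartheta$, $\Psi_{u(\vartheta)}$ and of their inverses are bounded by $C$. This proves \eqref{eq:bounds}.

The map $f$ differs from $B\times L\times\dots\times L$ by a function with values in $E^c$. So $Df$ preserves the flag $E^c\subset E^{cu}\subset TM$. It acts on $E^{cu}/E^c$ as multiplication by $\Delta$, and on $TM/E^{cu}$ as a constant diagonal matrix with entries $\lambda^{-1}$ and $\Delta^{-1}$. We take $\lambda^{-1}<C^{-1}\lambda^{-1/2}$ and $\Delta>C\lambda$. The linear graph transform then gives continuous invariant complements $E^u$ of $E^c$ in $E^{cu}$, and $E^s$ of $E^{cu}$ in $TM$. On these, $Df$ is continuously conjugate to the two quotient actions.
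\end{proof}

\section{Proof of Theorem~\ref{mteo:C} and Theorem~\ref{mteo:D}}\label{sec:CD}

\subsection{Orbits that follow the itineraries}

For $1\leq l\leq k$ let
\[
S_{k,l}=\{z\::\:|t|\leq3/4,\ \ 3\leq\kappa^l\,|h^{(k)}(y)-y_5|\leq30\},\qquad S_k=S_{k,k}.
\]
By (I) and \eqref{eq:local}, a point $w\in S_{k,l}$ visits the boxes $Q_i(3/4)$ according to the $k$th itinerary at the times $0,\dots,\ell_k-1$. We call the times $0,\dots,\ell_k$ a \emph{stage of index $k$}. The stage is \emph{successful} if every component $X_j$ of $f^{pm_k+1}(w)$ lies outside $Z_{k+k_0}$.

\begin{lema}\label{le:stage}
If $w\in S_{k,l}$ begins a successful stage, then $f^{\ell_k}(w)\in Q_5(3/4)$ and $f^{\ell_k+1}(w)\in S_{l+1}$.
\end{lema}

\begin{proof}
Put $q=k+k_0$. After time $pm_k+1$, the map $G$ is applied $q^2$ times to each $X_j$, which is in $U$ after $q$ of them. So at time $\ell_k$ we have $|x_j|\leq2\sigma^{q^2-q}$, $|s_j|\leq2/\lambda$ and $|\eta|\leq0.3$. This gives the first claim for large $k_0$. By \eqref{eq:swap} and (II), the next value of $y$ satisfies
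\[
|y-c_{l+1}|\leq2\kappa^{1-(p+2)(q^2-q)}\leq\kappa^{-\ell_{k+1}-k-1}\leq\kappa^{-\ell_{l+1}-l-1}.
\]
The middle inequality holds for large $k_0$, because $\ell_{k+1}+k=(p+1)q^2+O(q)$. Hence $\kappa^{l+1}(h^{(l+1)}(y)-y_5)\in[19,21]$.
\end{proof}

Let $\cP$ be the set of points whose orbit enters some $S_k$ and then performs successful stages of indices $k,k+1,k+2,\dots$ forever. Put
\begin{equation}\label{eq:chi}
\chi=\frac{(d-1)(p\log\lambda+\log\sigma)+(p+1)\log\kappa}{d(p+1)}.
\end{equation}

\begin{lema}\label{le:exponents}
For $w\in\cP$, both $\frac1n\log\m(Df^n|E^c_w)$ and $\frac1n\log\|Df^n|E^c_w\|$ tend to $\chi$, and the Birkhoff averages of $\omega_3(Y)$ diverge.
\end{lema}

\begin{proof}
Consider a successful stage that starts in $S_k$. By \eqref{eq:local}, the central derivative of its first $\ell_k$ steps is diagonal. The logarithms of the entries are
\[
m_k(p\log\lambda+\log\sigma)+O(k)\ \text{ for each }\partial_{x_j},\qquad m_k(p+1)\log\kappa+O(1)\ \text{ for }\partial_y.
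\]
Here the implied constants depend on $f$ but not on $k$. In the last step $\phi'$ vanishes, by (II). So this step permutes $\partial_{x_1},\dots,\partial_{x_{d-1}},\partial_y$ cyclically, up to factors bounded away from zero and infinity.

Over $d$ consecutive stages each basis vector occupies each position once. Since $m_{k+1}=m_k+O(k)$, these stages last $d(p+1)m_k+O(k)$ steps. Their central derivative is diagonal, with entries of modulus $\exp(d(p+1)m_k\chi+O(k))$. The time elapsed before stage $k$ is comparable to $k^3$. The accumulated errors and an incomplete group of stages contribute $O(k^2)$. The two limits follow.

The stages with $2^i\leq k<2^{i+1}$ occupy a block of times whose length is comparable to the time elapsed before it. If the Birkhoff averages converged, the averages over these blocks would have the same limit. But they vanish for odd $i$, and tend to $1/(p+1)$ along even $i$.
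\end{proof}

Let $\cE_0$ be the set of points whose forward orbit stays in $Q_1(3/4)\cup Q_3(3/4)\cup Q_4(3/4)$, and let $\cE=\bigcup_{n\geq0}f^{-n}(\cE_0)$. By \eqref{eq:local}, the values of $y$ on $\cE_0$ are covered, for every $n$, by $3^{n+1}$ intervals of length $2\kappa^{-n}$. They form a null set $\mathcal C\subset\R$. Hence $\cE$ has zero volume. Note that $f^{-1}(\cP)=\cP$ and $f^{-1}(\cE)=\cE$.

\begin{prop}\label{prop:main}
On any $C^2$ curve that is tangent to $E^{cu}$ and nowhere tangent to $E^c$, almost every point belongs to $\cP\cup\cE$.
\end{prop}

The proof occupies the next two subsections.

\subsection{Standard curves}

A compact piece of such a curve can be written
\[
\gamma(\tau)=w+\tau e_0+v(\tau),\qquad\tau\in I,
\]
with $v:I\to E^c$ and $\vartheta(\gamma(\tau))=\tau\bmod1$. Its image under $f$ has the same form in a new parameter $\Delta\tau+{\rm const}$, with a function $\tilde v$ that satisfies
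\begin{equation}\label{eq:graph}
|\tilde v'|\leq C'\Delta^{-1}(1+|v'|),\qquad|\tilde v''|\leq C'\Delta^{-2}(1+|v'|^2+|v''|).
\end{equation}
Here $C'$ does not depend on $\delta$ or $\Delta$. Call $\gamma$ \emph{admissible} if $|v'|,|v''|\leq\delta$, and \emph{standard} if in addition $2\leq|I|\leq4$. For large $\Delta$, \eqref{eq:graph} shows that images of admissible curves are admissible. It also shows that any curve as above has an iterate that can be cut into standard curves. So it suffices to prove Proposition~\ref{prop:main} for standard curves. Along a standard curve, $z$ moves by at most $4\delta$, and only in the directions of $E^c$.

Given a standard curve $\gamma$, cut $I$ into $\lfloor\Delta|I|/2\rfloor$ equal intervals. Their images under $f\circ\gamma$ are standard curves, which we call the \emph{children} of $\gamma$. A child is \emph{quiet} if its interval lies in $J_1\cup J_2$ modulo one. For large $\Delta$, every standard curve has a quiet child.

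Choose $\tau\in I$ uniformly at random. This determines a sequence $\gamma_0=\gamma,\gamma_1,\gamma_2,\dots$, in which $\gamma_{n}$ is the child of $\gamma_{n-1}$ that carries $f^{n}(\gamma(\tau))$. Each child is selected with probability at least $1/(2\Delta)$. Given $\gamma_0,\dots,\gamma_n$, the parameter of $f^n(\gamma(\tau))$ on $\gamma_n$ is uniformly distributed.

\begin{lema}\label{le:spread}
For a standard curve $\gamma$, an index $j$ and a Borel set $Z\subset\T$, the probability that $\gamma(\tau)\in Q_2(3/4)$ and that the component $X_j$ of $f(\gamma(\tau))$ lies in $Z$ is at most $120\|Z\|^{1/2}$.
\end{lema}

\begin{proof}
When $\gamma(\tau)\in Q_2(3/4)$, this component is $X_*+\xi(\tau)e$, where $X_*$ is constant and $\xi(\tau)=\lambda v_j(\tau)+\sin2\pi\tau$. We take $\lambda\delta\leq1$. The points of $\frac18+\frac14\Z$ cut $I$ into at most $17$ intervals. On each of them, either $|\xi'|\geq1$ throughout or $|\xi''|\geq1$ throughout. So $\xi$ is at most $34$-to-one, and $\{|\xi'|<\epsilon\}$ has measure at most $34\epsilon$ for $0<\epsilon\leq1$. The range of $\xi$ has length at most $6$. The set in question thus has measure at most $34\epsilon+34\cdot6\|Z\|/\epsilon$. Let $\epsilon$ tend to $\|Z\|^{1/2}$, and divide by $|I|\geq2$.
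\end{proof}

Let $\pi(\gamma)$ be the probability that $\gamma(\tau)\in\cP\cup\cE$. Since this set is invariant, $\pi(\gamma_n)$ is its conditional probability given $\gamma_0,\dots,\gamma_n$. By the martingale convergence theorem, $\pi(\gamma_n)$ tends almost surely to its indicator function. Proposition~\ref{prop:main} will therefore follow from
\begin{equation}\label{eq:goal}
\inf\{\pi(\gamma)\::\:\gamma\text{ standard}\}>0.
\end{equation}

\begin{lema}\label{le:start}
If a standard curve $\gamma$ lies in some $S_{k,l}$, then $\pi(\gamma)\geq1/2$.
\end{lema}

\begin{proof}
By Lemma~\ref{le:stage}, until the first failure all points of $\gamma$ perform stages of indices $k,l+1,l+2,\dots$, at the same times. Apply Lemma~\ref{le:spread} to $\gamma_n$, where $n$ is the time of the letter $2$ in one of these stages, of index $i$ say. The probability that the first failure occurs in this stage is at most $\epsilon_i=120\,d\,\|Z_{i+k_0}\|^{1/2}$. The total probability of failure is at most $2\sum_{i\geq1}\epsilon_i$. By Lemma~\ref{le:sink}, this is less than $1/2$ for large $k_0$.
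\end{proof}

\subsection{Orbits that drop out}

Put $K=N\setminus Q(3/2)$.

\begin{lema}\label{le:restart}
If a standard curve $\gamma$ meets $K$, then $\pi(\gamma)\geq1/(4\Delta)$.
\end{lema}

\begin{proof}
Let $z(\tau)$ be the $N$-component of $\gamma$, and let $z_0\in K$ be one of its values. Let $J\subset I$ be a lift of $J_0$. For $\tau\in J$, the maps $\Sigma=\Sigma_\tau$ and $H=H_\tau$ do not depend on $\tau$, and $\Sigma\cR(z_0)\notin Q(5/4)$. By \eqref{eq:sweep} and uniform continuity, if $\delta$ is small then the $Y$-component of $\Psi_{u(\tau)}\Sigma\cR(z(\tau))$, $\tau\in J$, sweeps out a segment of length at least $7$. For large $\lambda$, its image under $H$ has length at least
\[
7\lambda-2(3\lambda+\ell_*)\geq\ell_*.
\]
So some child of $\gamma$ has a point with $y=c_1$ and $|t|\leq1/2$. This child lies in $S_1$ if $4\delta\leq\kappa^{-\ell_1-1}$. Apply Lemma~\ref{le:start}.
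\end{proof}

We say that a standard curve has
\begin{itemize}
\item \emph{type $i$}, $1\leq i\leq4$, if it lies in $Q_i(3/4)$;
\item \emph{type $5$}, if it lies in $Q_5(3/2)$;
\item \emph{type $0$}, if it meets $K$, or if it lies in $Q_i(3/2)$ for some $i\leq4$ and has a point with $|y-y_i|>3/4$.
\end{itemize}
A standard curve without a type lies in $Q(3/2)$ and has $|t|>3/4$. Its quiet children have a type. Formulas \eqref{eq:local} and \eqref{eq:swap} also give the following rules.
\begin{itemize}
\item[(a)] Children of a curve of type $1$, and quiet children of a curve of type $5$, have type $0$, $1$ or $2$.
\item[(b)] Children of a curve of type $2$, $3$ or $4$ have type $0$, $3$, $4$ or $5$.
\end{itemize}
A curve of type $0$ that misses $K$ has $1/2\leq|y-y_i|\leq3/2$ throughout. Its quiet children have $50\leq|y-\bar y_i|\leq150$, so they lie in $K$. Hence
\begin{equation}\label{eq:type0}
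\pi(\gamma)\geq\pi_0:=1/(8\Delta^2)\qquad\text{for every $\gamma$ of type $0$.}
\end{equation}

It remains to exclude that an orbit circulates through the boxes forever without following the itineraries. The random factors $a$ and $b$ serve this purpose. Call a curve of type $5$ \emph{regular} if, along it,
\[
100\,(\osc x_{d-1}+\osc y)<\max|x_{d-1}|.
\]

\begin{lema}\label{le:regular}
If $\gamma$ is regular, then $\pi(\gamma)\geq\pi_0$.
\end{lema}

\begin{proof}
Let $x_*,\eta_*$ be the values of $x_{d-1},\eta$ at a point where $|x_{d-1}|$ is maximal. Then $0<|x_*|\leq3/2$. So there are an integer $j\geq0$ and $a_*\in[1,\kappa]$ with $a_*|x_*|=5\kappa^{-j}$. By (III), there are $n\in\{1,2\}$ and $k\leq\infty$ with $\phi(n\eta_*)=c_k$.

Choose $\tau_*\in I$, lying in $J_n'$ modulo one, with $a(\tau_*)=a_*$. Let $\tilde\gamma$ be a child whose interval contains $\tau_*$. For large $\Delta$ we have $u=0$, $b=n$ and $|a-a_*|\leq0.01$ on that interval. By \eqref{eq:swap}, the coordinate $y$ on $\tilde\gamma$ satisfies
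\[
|y-c_k-a_*x_*|\leq0.01|x_*|+a_*\osc_\gamma x_{d-1}+2\osc_\gamma y\leq0.04\,a_*|x_*|.
\]
Therefore
\[
4\kappa^{-j}\leq|y-c_k|\leq6\kappa^{-j}\quad\text{and}\quad|t|\leq3/4\qquad\text{on }\tilde\gamma.
\]

Suppose that $j\leq\ell_k$. By (I), the points of $\tilde\gamma$ follow the itinerary of $c_k$ inside the boxes $Q_i(3/4)$ at all times before $j$. At time $j$ the orbit of $c_k$ is within $0.2$ of some $y_i$, so these points have $3.8\leq|y-y_i|\leq6.2$. The centers are at least $10$ apart, so $f^j(\tilde\gamma)\subset K$. Lemma~\ref{le:restart} gives $\pi(\tilde\gamma)\geq1/(4\Delta)$.

Suppose instead that $j=\ell_k+i$ with $i\geq1$. On $\tilde\gamma$ we have
\[
h^{(k)}(y)-y_5=20\kappa^{-k}+\xi\kappa^{-i},\qquad4\leq|\xi|\leq6.
\]
The modulus of this number lies between $3\kappa^{-l}$ and $30\kappa^{-l}$, where $l=\min(i,k)$. So $\tilde\gamma\subset S_{k,l}$, and Lemma~\ref{le:start} gives $\pi(\tilde\gamma)\geq1/2$.

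In both cases $\pi(\gamma)\geq\pi(\tilde\gamma)/(2\Delta)\geq\pi_0$.
\end{proof}

\begin{lema}\label{le:type2}
If $\gamma$ has type $2$, then $\pi(\gamma)\geq\pi_0/2$.
\end{lema}

\begin{proof}
Let $T\geq1$ be the first time at which $\gamma_T$ has type $0$ or $5$. By (b), the curves $\gamma_n$ with $1\leq n<T$ have type $3$ or $4$. If $T=\infty$, the point belongs to $\cE$. By \eqref{eq:type0} and Lemma~\ref{le:regular}, it is enough to show that the following event has probability at most $1/2$: the time $T$ is finite, and $\gamma_T$ has type $5$ and is not regular.

Let $\Omega=\max(\kappa,\max G')$. By \eqref{eq:local}, the derivatives of $x_{d-1}$ and $y$ with respect to the parameter of $\gamma_T$ are at most $\delta(\Omega/\Delta)^{T-1}$. If $\gamma_T$ has type $5$ and is not regular, then
\[
|x_{d-1}|\leq800\,\delta\,(\Omega/\Delta)^{T-1}\qquad\text{on all of }\gamma_T.
\]
So on the event in question, the component $X_{d-1}$ of $f(\gamma(\tau))$ lies in the fixed set
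\[
Z=\bigcup_{n\geq0}G^{-n}\big\{|x|\leq800\,\delta\,(\Omega/\Delta)^n,\ |s|\leq2\big\}.
\]
Since $\sigma\leq G'\leq\Omega$, taking the preimage under $G$ multiplies $\|\cdot\|$ by at most $(\Omega+1)/\sigma$. For large $\Delta$ we get
\[
\|Z\|\leq1600\,\delta\sum_{n\geq0}\Big(\frac{\Omega(\Omega+1)}{\sigma\Delta}\Big)^n\leq3200\,\delta.
\]
By Lemma~\ref{le:spread}, the probability is at most $120(3200\,\delta)^{1/2}$. This is less than $1/2$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Start from a curve of type $1$. By (a), either all $\gamma_n$ have type $1$, and the point is in $\cE$, or some $\gamma_n$ has type $0$ or $2$. Stopping at the first such time gives $\pi\geq\pi_0/2$ for type $1$. Passing to a quiet child and using (a) gives $\pi\geq\pi_0/(4\Delta)$ for type $5$. For types $3$ and $4$, stop at the first curve of type $0$ or $5$; by (b), the same bound holds. A curve without a type has a child with one. Hence $\pi\geq\pi_0/(8\Delta^2)$ for all standard curves, which is \eqref{eq:goal}.
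\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{mteo:C}]
Choose $p$ with $\frac{(d-1)p}{d(p+1)}>c$. By \eqref{eq:chi}, the ratio $\chi/\log(C\lambda)$ tends to this fraction as $\lambda\to\infty$. By \eqref{eq:bounds}, $R(f)\leq\log(C\lambda)$. So we may choose $\lambda$, and then the other parameters in \eqref{eq:order}, with $\chi>0$ and $\chi>cR(f)$.

Apply Proposition~\ref{prop:main} to the lines parallel to $e_0$. By Fubini's theorem $\cP\cup\cE$ has full volume, and hence so does $\cP$. Lemma~\ref{le:exponents} now gives (2) and the central limits in (1); in particular $R(f)\geq\chi>0$. By the proof of Proposition~\ref{prop:PH}, non-zero vectors of $E^u$ have exponent $\log\Delta$, and those of $E^s$ have exponent $-\log\lambda$ or $-\log\Delta$. Decomposing $v$ along the continuous splitting gives the rest of (1).

Suppose that $\mu$ is an SRB measure. Its Pesin unstable manifolds are smooth, and their tangent spaces contain $E^u$ and are contained in $E^{cu}$. So they are locally smoothly foliated by curves as in Proposition~\ref{prop:main}. Hence $\cP\cup\cE$ has full volume in each of them, and $\mu(\cP\cup\cE)=1$. By Birkhoff's theorem and Lemma~\ref{le:exponents}, $\mu(\cP)=0$. Since $\cE$ is the increasing union of the sets $f^{-n}(\cE_0)$, we get $\mu(\cE_0)=1$.

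Thus the whole orbit of $\mu$-almost every point lies in $\cE_0$, where $Df\,\partial_y=\kappa\,\partial_y$. So $\partial_y$ is tangent to the unstable manifold at $\mu$-almost every point. The conditional measure on almost every unstable manifold $W$ is then carried by the points at which $y\in\mathcal C$ and $y|W$ is a submersion. As $\mathcal C$ is null, these points have zero volume in $W$. This contradiction proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mteo:D}]
Repeat the construction with $\T=\R/10^4\Z$, $e=1$ and $\ell_*=10^4$, letting $L$ and $B$ be multiplication by large integers $\lambda$ and $\Delta$. Delete the coordinates $s_j,t$, together with the conditions on them and the factors $\zeta(s_j),\zeta(t)$. Segments and their lengths are taken in the universal cover. The derivative estimates of Proposition~\ref{prop:PH} show that $f$ is a local diffeomorphism of a torus of dimension $d+1$.

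Lemma~\ref{le:sink}, Lemmas~\ref{le:stage} and~\ref{le:exponents}, and the proof of Proposition~\ref{prop:main} use only forward images, preimages of sets, and inverses of lifts to a line. They hold unchanged. The set $\cE$ is again null, since preimages of null sets under a local diffeomorphism are null. So $\cP$ has full volume. The Birkhoff averages of $\omega_3(Y)$ diverge on $\cP$, which excludes both physical measures and absolutely continuous invariant probabilities.

Finally, images of admissible curves are admissible, so $Df^ne_0=\Delta^n(e_0+v_n)$ with $v_n\in E^c$ and $|v_n|\leq\delta$. Hence $\m(Df^n)$ equals $\min(\Delta^n,\m(Df^n|E^c))=\m(Df^n|E^c)$ up to a bounded factor. On $\cP$ we obtain $\frac1n\log\m(Df^n)\to\chi>0$.
\end{proof}

\noindent\emph{Remark.} The diffeomorphism of Theorem~\ref{mteo:C} is not mostly expanding, in agreement with \cite{AV}. Indeed, let $Y_*$ be the fixed point of $(y,t)\mapsto(h_3(y),t_3+t/\lambda)$. Area on the invariant torus $\T\times\{(0,\dots,0,Y_*)\}$ is a Gibbs $u$-state with the negative central exponent $\log\sigma$.

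We do not decide the case of equality in \eqref{eq:threshold} for $d\geq2$. The argument also needs the fast factor, so it leaves open the question for local diffeomorphisms of surfaces, and for splittings $E^s\oplus E^{cu}$ with $\dim E^{cu}=2$ and no strong unstable bundle.

\end{document}
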